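# 3D Magnetic Schrödinger Operator: Classical Trajectories, the Second Term of Dirac Energy and the Failure of the Gradient Expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the semiclassical Schrödinger operator in $\mathbb R^3$ with smooth periodic electric and magnetic potentials, that is, the slowly varying electron gas. Its Dirac (exchange) energy agrees with the local density approximation up to a relative error $O(h^2|\log h|)$. If classical loops are rare, we compute this error up to $o(h^2)$. It is the sum of a logarithmic magnetic term, Sham's gradient term, and an integral over all classical trajectories at the Fermi level. For weak potentials depending on one variable, the last term changes Sham's coefficient $7/81$ into the Antoniewicz–Kleinman coefficient $10/81$. In general it is not local, so the gradient expansion of the exchange energy is false at second order.

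## 0. Introduction

We study the operator
$$H=\mathbf P^2+V(x),\qquad \mathbf P=-ih\nabla-\mathbf A(x),\tag{0.1}$$
in $L^2(\mathbb R^3)$ as $h\to+0$. The potentials are smooth, real, and periodic with respect to a lattice with cell $\mathcal O$. We put $\mathbf B=\operatorname{curl}\mathbf A$ and assume throughout that
$$V=-k^2,\qquad k(x)>0.\tag{0.2}$$
Let $e(x,y)$ be the kernel of the spectral projector $E$ of $H$ onto $(-\infty,0]$, and let $\rho(x)=e(x,x)$. The Dirac energy per cell and its local density approximation are
$$\mathsf I=\int_{\mathcal O}\int_{\mathbb R^3}\frac{|e(x,y)|^2}{|x-y|}\,dx\,dy,\qquad \mathsf I^{\rm LDA}[\rho]=\frac1{4\pi^3}\int_{\mathcal O}(6\pi^2\rho)^{4/3}dx.\tag{0.3}$$
Both are of order $h^{-4}$. For electrons with two spin states, $-\mathsf I$ is the exchange energy of the filled Fermi sea.

Expressions of this kind enter the ground state energy of heavy atoms [B, GS]. Ivrii [I1, I2] approximated a localized version of $\mathsf I$ by its Weyl expression, with remainder $O(h^{-3})$ up to a logarithm. In [I2] he followed the estimates into strong magnetic fields and identified loops as the main obstacle. Related rigorous results are a boundary correction for free electrons in a box [CF] and the validity of the local density approximation at leading order [LLS].

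Density functional theory predicts the next term. For $\mathbf A=0$ the *gradient expansion* asserts that
$$\mathsf I=\mathsf I^{\rm LDA}[\rho]+\frac{9\mu}{16\pi^3}\int_{\mathcal O}\big|\nabla(6\pi^2\rho)^{1/3}\big|^2dx+o(h^{-2})\tag{0.4}$$
with a universal constant $\mu$. Sham [S] found $\mu=7/81$ by screening the interaction; see also [GD]. Antoniewicz and Kleinman [AK] found $\mu=10/81$ from the linear response with the bare interaction; see also [EV, SvB]. Singular behaviour of exchange was noticed in [GR], and for the exchange energy per particle in [AM]. Nevertheless, (0.4) with $\mu=10/81$ is treated as exact for slowly varying densities [PCSB], and it is imposed on functionals in common use [P, TLPM].

We find the true next term. It depends on the Hamiltonian flow of $p=|\xi-\mathbf A|^2+V$. Let $\Sigma$ be the level set $\{p=0\}$ modulo the lattice, with the Liouville measure $d\sigma=\delta(p)\,dx\,d\xi$. Let $x_t\in\mathbb R^3$ be the position at time $t$. Our non-degeneracy condition allows loops but limits their number:

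> **(L)** For every $t_*>0$ there are $C,\beta>0$ such that, for all $r>0$ and $T\ge1$,
> $$\sigma\{\,|x_t-x_0|\le r\ \text{ for some } t_*\le|t|\le T\,\}\le Ce^{CT}r^\beta .$$

It holds in the following two cases, whatever the size of the potentials.

* $V$ and $\mathbf A$ do not depend on $x_3$, and $A_3=0$. Then $|x_t-x_0|\ge2|t\xi_3|$. The planar motion may be trapped or chaotic.
* $\mathbf A=0$ and $V=V_1(x_1)+V_2(x_2)+V_3(x_3)$. By (0.2), on each trajectory one of the three velocities stays away from zero.

From now on, spatial integrals without limits are taken over $\mathcal O$. Define
$$\mathcal N(\delta)=\frac1{8\pi^4}\int_\Sigma\int_{\{t>0:\ |x_t-x_0|>\delta\}}\frac{dt\,d\sigma}{t^2|x_t-x_0|}-\frac1{4\pi^3\delta^2}\int k^2-\frac{\log(1/\delta)}{72\pi^3}\int|\mathbf B|^2 .\tag{0.5}$$

Our main result is Theorem 3.3. It states that without any dynamical assumption
$$\mathsf I-\mathsf I^{\rm LDA}[\rho]=O(h^{-2}|\log h|).\tag{0.6}$$
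Under (L), the limit $\mathcal N=\lim_{\delta\to0}\mathcal N(\delta)$ is finite and, with Euler's constant $\gamma$,
$$h^2\big(\mathsf I-\mathsf I^{\rm LDA}[\rho]\big)=\frac1{72\pi^3}\int|\mathbf B|^2\Big(\log\frac{2k}h+\gamma-2\Big)+\frac7{144\pi^3}\int|\nabla k|^2+\mathcal N+o(1).\tag{0.7}$$
For $\mathbf A=0$ the right-hand side converges to
$$\mathcal C=\frac1{18\pi^3}\int|\nabla k|^2+\frac1{8\pi^4}\int_0^\infty\frac{dt}{t^2}\int_\Sigma\Big(\frac1{|x_t-x_0|}-\frac1{t|\dot x_0|}\Big)d\sigma .\tag{0.8}$$

The first term of (0.7) shows that (0.6) is optimal. It corresponds to the logarithm in the orbital susceptibility found in [VRG]. The second term is Sham's. The third appears to be new, and it decides the status of (0.4):

* For weak potentials depending on one variable, (0.8) gives $\mu=10/81$ to leading order in the amplitude (Theorem 4.1).
* Barriers separated by uniform gas of width $L$ contribute to $\mathcal C$ an interaction of exact order $1/L$ (Theorem 4.2). Hence **(0.4) is false for every $\mu$, and no local functional can replace its gradient term.**

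Several ingredients are known. The Tauberian method is that of [I1, I2], and the separation of looping points comes from [DG, SZ]. The local calculation is the one done formally in [S, GD]. Proposition 2.2 is a variant of the semiclassical formula for transition amplitudes [Ze]; compare [DL]. The new points are identity (2.2), which shows that the density absorbs the Weyl remainder, and estimates that are summable over all distances between $h$ and $1$.

### Plan of the paper

Section 1 describes the Tauberian approximation of $e(x,y)$ near the diagonal and estimates its error. Section 2 inserts these estimates into $\mathsf I$. In Section 3 we evaluate the resulting terms and prove the main theorem. Section 4 treats the gradient expansion.

## 1. Pointwise asymptotics

### 1.1. Preliminaries

We identify operators with their kernels. For periodic kernels, $\iint$ means integration over $x\in\mathbb R^3$, $y\in\mathcal O$. The trace per cell $\operatorname{Tr}K=\int K(x,x)dx$ is positive and cyclic. We write
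$$\|K\|_2^2=\iint|K|^2,\qquad \|K\|_{(r)}^2=\iint_{|x-y|\le r}|K|^2,\qquad \mathsf I_w(K)=\iint w(x-y)|K|^2 .$$
The product $wK$ has kernel $w(x-y)K(x,y)$. A kernel is *negligible*, written $K\equiv0$, if it is $O(h^\infty)$ uniformly and in $\|\cdot\|_2$.

Let $U(t)=e^{-itH/h}$ and $\hat f(t)=\int f(\lambda)e^{it\lambda}d\lambda$, so that $f(H/h)=(2\pi)^{-1}\int\hat f(t)U(t)dt$. Fix small $t_0,\nu>0$, and a cut-off $\chi_0$ of small support that equals $1$ near $0$. The class $S_\nu$ consists of symbols with $|\partial^\alpha b|\le C_\alpha h^{-\nu|\alpha|}$. We use four standard facts [DS, Zw, BR].

**(a) Parametrix.** For $|t|\le t_0$ and a smooth family $N(t)$ of classical $h$-pseudodifferential operators,
$$U(t)N(t)\chi_0(H)\equiv(2\pi h)^{-3}\int e^{i(S(t,x,\xi)-y\cdot\xi)/h}a(t,x,\xi,h)\,d\xi .\tag{1.1}$$
Here $S=x\cdot\xi-tp+t^2S_2(t,x,\xi)$, and $S_2$, $a$ are smooth up to $h=0$. On the support of $a$ we have $|\xi-\mathbf A|\asymp1$.

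**(b) Short-time trace formula.** If $\hat g\in C_c^\infty([-t_0,t_0])$ and $b\in S_\nu$ is periodic, then
$$\operatorname{Tr}g(H/h)\operatorname{Op}(b)=(2\pi)^{-3}h^{-2}\Big(\hat g(0)\int_\Sigma b\,d\sigma+O(h^{1/2})\Big),\tag{1.2}$$
and $g(H/h)(x,x)=O(h^{-2})$.

Every bounded rapidly decreasing $f$ has a majorant $g\ge|f|$ of this type, namely a weighted sum of translates of one nonnegative such function. Hence
$$\|f(H/h)\|_2^2+\sup|f(H/h)(x,y)|\le Ch^{-2}.\tag{1.3}$$

**(c) Egorov's theorem.** Let $b\in S_\nu$ be supported near $\Sigma$, and let $|t|\le c|\log h|$ with $c$ small. Modulo $O(h^\infty)$, the operator $U(t)\operatorname{Op}(b)U(-t)$ has a symbol in $S_{1/4}$ supported in the image of $\operatorname{supp}b$ under the flow. For bounded $t$ and classical $b$, this symbol is classical and its principal part is $b$ transported by the flow.

**(d) Non-concentration.** For $h\le r\le1$,
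$$\|K\|_{(r)}^2\le Cr\big(\|K\|_2^2+h^{-2}\|HK\|_2^2\big).\tag{1.4}$$
To see this, consider $u=K(\cdot,y)$. Microlocally away from $\Sigma$, its norm is $O(\|Hu\|+h\|u\|)$. Near a point of $\Sigma$ where $\partial_{\xi_j}p\ne0$, the operator $H$ is an elliptic factor times $hD_j-a(x,hD')$. The energy inequality then bounds the $L^2$ norm on every plane $x_j=\text{const}$ by $C(\|u\|+h^{-1}\|Hu\|)$, as in [Zw, Chapter 7]. Integration over a slab of width $2r$ and over $y$ gives (1.4).

### 1.2. Tauberian approximation

Let $\chi\in C_c^\infty([-t_0,t_0])$ be real, even, and equal to $1$ on $[-t_0/2,t_0/2]$. Put
$$E^{\mathsf T}=\frac1{2\pi i}\int\frac{\chi(t)}{t-i0}U(t)\,dt,\qquad \Pi=\frac1{2\pi h}\int\chi(t)U(t)\,dt,\qquad R=E-E^{\mathsf T}.$$
Thus $\Pi$ is the derivative of $E^{\mathsf T}$ with respect to the Fermi level. Also $R=f_R(H/h)$, where $f_R$ is real, bounded and rapidly decreasing, and $\hat f_R=(1-\chi)/(it)$. We denote the diagonal values of $E^{\mathsf T}$ and $R$ by $\rho^{\mathsf T}$ and $\rho_R$.

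**Proposition 1.1.** *There is $\delta_0>0$ such that the following holds modulo negligible kernels. Write $x=X+rz/2$, $y=X-rz/2$, $h=r\epsilon$, with $0\le r\le\delta_0$ and $0<\epsilon\le1$.*

*(i) For fixed $\epsilon$, the function $h^3E^{\mathsf T}(x,y)$ is smooth in $(X,z,r)$ for $|z|\le1$, up to $r=0$.*

*(ii) For $1/2\le|z|\le1$,*
$$h^3E^{\mathsf T}(x,y)=\epsilon^2\sum_\pm e^{i\Psi_\pm/\epsilon}\,b_\pm(X,z,r,\epsilon).$$
*Here $b_\pm$ is smooth up to $r=0$ and $\epsilon=0$, and $\Psi_\pm(X,z,r)$ is real, smooth, and equal to $z\cdot\mathbf A(X)\pm k(X)|z|$ at $r=0$.*

*(iii) For $|x-y|\le\delta_0$ we have $H\Pi\equiv0$, $|\Pi|\le Ch^{-2}(h+|x-y|)^{-1}$, and*
$$h(\mathbf P\Pi+\Pi\mathbf P)=i(x-y)E^{\mathsf T}+Z,\qquad |Z|\le Ch^{-1}(h+|x-y|).\tag{1.5}$$

*Proof.* Modulo a negligible term, $E^{\mathsf T}(1-\chi_0(H))$ is a fixed smooth function of $H$, compactly supported on the spectrum. Its contribution to $h^3E^{\mathsf T}$ has the form $\int e^{iz\cdot\xi/\epsilon}a_0(x,\xi,r\epsilon)d\xi$. This is smooth, and it is flat at $\epsilon=0$ when $|z|\ge1/2$.

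For the remaining part we use (1.1) with $t=r\tau$. Up to a constant factor it gives
$$\iint\frac{\chi(r\tau)}{\tau-i0}\,e^{i\Psi/\epsilon}a(r\tau,x,\xi,r\epsilon)\,d\tau\,d\xi,\qquad \Psi=z\cdot\xi-\tau p(x,\xi)+r\tau^2S_2(r\tau,x,\xi).$$
For $|\tau|\ge C$ we have $|\nabla_\xi\Psi|\ge c|\tau|$, since $|r\tau|\le t_0$. Integration by parts in $\xi$ gains arbitrary powers of $\epsilon/|\tau|$. Each derivative in the parameters loses only a fixed power of $|\tau|/\epsilon$. So this region contributes a smooth function that is flat at $\epsilon=0$. This proves (i).

If $|z|\ge1/2$, the region $|\tau|\le c$ is non-stationary as well. For $c\le|\tau|\le C$ and $r=0$, the critical points are given by $z=2\tau(\xi-\mathbf A)$ and $|\xi-\mathbf A|=k$. There are two of them, both non-degenerate, with critical values $z\cdot\mathbf A\pm k|z|$. They persist for small $r$. Stationary phase in the four variables $(\tau,\xi)$ gives (ii), the flat terms being absorbed into $b_+$.

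The same argument with $r=\max(h,|x-y|)$ applies to other amplitudes. For $j=0,2$ it gives
$$\Big|\int\chi(t)\,t^j\,U(t)N(t)\chi_0(H)\,dt\Big|\le Ch^{-3}\epsilon^2r^{j+1}=Ch^{-1}r^{j-1}.\tag{1.6}$$
The case $j=0$ bounds $\Pi$. In $H\Pi$ the function $\chi$ is replaced by $\chi'$, and the phase is then non-stationary for $|x-y|\le\delta_0$.

Finally, the Heisenberg operators satisfy $\dot x(t)=2\mathbf P(t)$. The trapezoid rule for $x(t)-x=2\int_0^t\mathbf P(s)ds$ gives
$$[x,U(t)]=t\big(\mathbf PU(t)+U(t)\mathbf P\big)-t^3U(t)N(t),\qquad N(t)=\int_0^1s(1-s)\ddot{\mathbf P}(st)\,ds .$$
Multiply by $\chi(t)/(2\pi t)$ and integrate. This gives the identity in (1.5), with $Z=(2\pi)^{-1}\int\chi t^2U(t)N(t)dt$.

Away from the level $0$, the functions of $H$ defining $E^{\mathsf T}$ and $\Pi$ are locally constant up to $O(h^\infty)$. Hence $[x,E^{\mathsf T}]$ and $\mathbf P\Pi+\Pi\mathbf P$ are microlocalized at this level, and $Z\equiv Z\chi_0(H)$. By (c), the bound (1.6) with $j=2$ applies to $Z\chi_0(H)$. ∎

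### 1.3. Calculations

Let
$$G(X,u)=(2\pi)^{-3}\int_{|\xi|\le k(X)}e^{iu\cdot\xi}d\xi .$$
Denote by primes the derivatives of $G$ with respect to $k^2$. With $v=k|u|$,
$$G=\frac{k^3(\sin v-v\cos v)}{2\pi^2v^3},\quad G'=\frac{k\sin v}{4\pi^2v},\quad G''=\frac{\cos v}{8\pi^2k},\quad G'''=-\frac{v\sin v+\cos v}{16\pi^2k^3}.\tag{1.7}$$

**Proposition 1.2.** *For bounded $u$,*
$$h^6\big|E^{\mathsf T}(X+\tfrac h2u,X-\tfrac h2u)\big|^2=G^2+2h^2GG_2+O(h^3),\tag{1.8}$$
$$h^3\rho^{\mathsf T}=(G+h^2G_2)|_{u=0}+O(h^3),\qquad h^3\Pi(X,X)=\frac{k}{4\pi^2}+O(h).\tag{1.9}$$
*The average of $G_2(X,u)$ over the directions of $u$ equals*
$$-\Big(\frac5{36}\Delta V+\frac1{18}|\mathbf B|^2\Big)G''+\Big(\frac1{18}\Delta V+\frac29|\mathbf B|^2+\frac13|\nabla k|^2\Big)k^2G'''.\tag{1.10}$$

*Proof.* By Proposition 1.1(i), there are Taylor expansions in $h$. Their coefficients depend smoothly on the Fermi level $\lambda$ near $0$, and those of $\Pi$ are the $\lambda$-derivatives of those of $E^{\mathsf T}$.

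Integrating $E^{\mathsf T}$ against $\varphi(\lambda)\in C_c^\infty$ produces $f(H)$ modulo $O(h^\infty)$, where $f(s)=\int_s^\infty\varphi$. So the coefficients can be read off from the Weyl symbol of $f(H)$. Modulo $O(h^4)$, this symbol is [G]
$$f(p)-\frac{h^2}8\big(p_{x_ix_j}p_{\xi_i\xi_j}-p_{x_i\xi_j}p_{x_j\xi_i}\big)f''(p)-\frac{h^2}{24}\big(p_{x_ix_j}p_{\xi_i}p_{\xi_j}-2p_{x_i\xi_j}p_{\xi_i}p_{x_j}+p_{\xi_i\xi_j}p_{x_i}p_{x_j}\big)f'''(p).$$

The quantities in question are gauge invariant, and Proposition 1.1 does not use periodicity. We may therefore assume that $\mathbf A(X)=0$ and that $\partial_iA_j(X)$ is antisymmetric. The leading Taylor coefficient is then $G$, which is real. Terms odd in $\xi$ have imaginary Fourier transforms that vanish at $u=0$, so they do not enter (1.8) or (1.9). The even part of the $h^2$ coefficient is
$$-\Big(\frac14\Delta V+\frac12|\mathbf B|^2\Big)f''-\frac1{12}\Big(|\nabla V|^2+2V''[\xi,\xi]+4|\mathbf B\times\xi|^2\Big)f''' .$$

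Averaging over directions replaces $V''[\xi,\xi]$ by $\frac13|\xi|^2\Delta V$ and $|\mathbf B\times\xi|^2$ by $\frac23|\mathbf B|^2|\xi|^2$. For the step function $f$, the inverse Fourier transforms of $f''$, $f'''$ and $|\xi|^2f'''$ are $G''$, $-G'''$ and $-(k^2G'''+2G'')$. Since $|\nabla V|^2=4k^2|\nabla k|^2$, we obtain (1.10). ∎

### 1.4. Tauberian estimate

For $r\le\delta_0$ put $\vartheta(r)=|\log r|^{-1}$ if (L) holds, and $\vartheta(r)=1$ otherwise. We first show that long times contribute little near the diagonal.

**Proposition 1.3.** *Assume (L). There are $c,\beta',r_0>0$ with the following property. Let $h\le r\le r_0$, let $\hat g$ be supported in $t_0/2\le|t|\le c|\log r|$, and let $|g(\lambda)|\le C_N\langle\lambda\rangle^{-N}$ for all $N$. Then*
$$\|g(H/h)\|_{(r)}^2\le Ch^{-2}r^{1+\beta'},$$
*where $C$ depends on $g$ only through the $C_N$.*

*Proof.* Put $T=c|\log r|$ and $s=r^{\nu/2}$. Let $\mathcal L(s)\subset\Sigma$ be the set of points with $|x_t-x_0|\le s$ for some $t_0/2\le|t|\le T$. For small $c$, the Lipschitz constant of the flow up to time $T$ is $O(s^{-1/2})$. Also (L) gives $\sigma(\mathcal L(2s))\le Cs^{\beta/2}$.

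Take a periodic $\psi\in S_\nu$ with $0\le\psi\le1$, equal to $1$ on the $C_1s^2$-neighbourhood of $\mathcal L(s)$ and supported in its $2C_1s^2$-neighbourhood. Then $\Sigma\cap\operatorname{supp}\psi\subset\mathcal L(2s)$. Let $Q=\operatorname{Op}(\psi)$.

Consider a point of $\operatorname{supp}(1-\psi)$ with $|p|\le s^2$. If $C_1$ is large, the nearest point of $\Sigma$ lies outside $\mathcal L(s)$. The trajectory of the given point therefore satisfies $|x_t-x_0|\ge s/2$ on the support of $\hat g$.

The operator $g(H/h)$ is microlocalized in $\{|p|\le s^2\}$, because $s^2\ge h^\nu$. Apply (c) with a spatial partition of unity of mesh $s/32$. It shows that the kernel of $g(H/h)(1-Q)$ is $O(h^\infty)$ for $|x-y|\le r$.

It remains to estimate $g(H/h)Q$. Choose a majorant $g_0\ge\langle\lambda\rangle^2|g|^2$ as in (b). By (1.4) and (1.2),
$$\|g(H/h)Q\|_{(r)}^2\le Cr\operatorname{Tr}g_0(H/h)QQ^*\le Ch^{-2}r\,(s^{\beta/2}+h^{1/2}).\qquad ∎$$

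**Proposition 1.4.** *For $h\le r\le\delta_0$ and $j=0,1$,*
$$\|(H/h)^jR\|_{(r)}\le Ch^{-1}r^{1/2}\vartheta(r)^{1+j}.\tag{1.11}$$
*Moreover, the function $R^\sharp(y)=\sup_{|x-y|\le h}(|R|+h|\nabla_xR|)$ satisfies*
$$\|R^\sharp\|_{L^2(\mathcal O)}\le Ch^{-2}\vartheta(h).\tag{1.12}$$

*Proof.* With $\vartheta=1$, (1.11) follows from (1.3) and (1.4). So assume (L) and let $r$ be small. It suffices to estimate $\|\cdot\|_{(r/2)}$.

Put $T=c|\log r|$. The Fourier transform of $f_R(\lambda)-f_R(T\lambda)$ is $(\chi(t/T)-\chi(t))/(it)$. Proposition 1.3 applies to this difference and to its product with $\lambda$. It remains to treat $f(\lambda)=\lambda^jf_R(T\lambda)$. We have $|f(\lambda)|\le T^{-j}g(T\lambda)$ with a fixed majorant $g$ as in (b).

Choose $w_1\in C_c^\infty(\{|z|\le1\})$ that is nonnegative, positive definite, and at least $1$ for $|z|\le1/2$. Put $w(z)=w_1(z/r)$. Then $w(z)=\int m(q)e^{iq\cdot z}dq$ with $m\ge0$, and
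$$\mathsf I_w(f(H/h))=\int m(q)\operatorname{Tr}\big(e^{iq\cdot x}f(H/h)e^{-iq\cdot x}f(H/h)\big)dq .$$
The trace of a product of two positive operators is nonnegative. So this expression does not decrease when $f$ is replaced by a majorant of $|f|$. Hence
$$\|f(H/h)\|_{(r/2)}\le CT^{-j}\|g(TH/h)\|_{(r)} .$$

Split the Fourier transform $T^{-1}\hat g(t/T)$ using $\chi$ and $1-\chi$. The first part is $T^{-1}$ times a function bounded in the Schwartz class. By (1.3) and (1.4) it contributes $CT^{-1}h^{-1}r^{1/2}$. The second part is covered by Proposition 1.3. This proves (1.11).

For (1.12), note that $R\equiv\chi_0(H)R$, also after differentiation. The kernels of $\chi_0(H)$ and $h\nabla\chi_0(H)$ are $O(h^{-3}(1+|x-y|/h)^{-N})$. By the Cauchy–Schwarz inequality,
$$\|R^\sharp\|^2_{L^2}\le Ch^{-3}\sum_{l\ge0}2^{-10l}\|R\|^2_{(2^lh)}+O(h^\infty).$$
Now use (1.11), and (1.3) when $2^lh>\delta_0$. ∎

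## 2. Dirac energy: estimates

Fix $\eta\in C_c^\infty((1/2,1))$ with $\eta\ge0$ and $\int\eta=1$. Put $\zeta(s)=\int_s^\infty\eta$. For $\delta\le\delta_0$ we split the interaction:
$$\frac1{|z|}=w_\delta(z)+w^\delta(z),\qquad w_\delta(z)=\frac{\zeta(|z|/\delta)}{|z|}=\int_0^\delta\eta\Big(\frac{|z|}r\Big)\frac{dr}{r^2}.$$
We always let $h\to0$ first and $\delta\to0$ afterwards. Constants without the subscript $\delta$ do not depend on $\delta$.

### 2.1. Near the diagonal

Replacing $E$ by $E^{\mathsf T}$ may change $\mathsf I$ by far more than $h^{-2}$. The next proposition shows that $\mathsf I^{\rm LDA}$ changes by the same amount.

Let $\Theta=\sum\vartheta(r)^2$, summed over $r=2^{-l}\delta\ge h$. Then $\Theta\le C|\log h|$ always, and $\Theta\le C/|\log\delta|$ under (L).

**Proposition 2.1.**
$$\Big|\mathsf I_{w_\delta}(E)-\mathsf I^{\rm LDA}[\rho]-\mathsf I_{w_\delta}(E^{\mathsf T})+\mathsf I^{\rm LDA}[\rho^{\mathsf T}]\Big|\le Ch^{-2}\big(\Theta+\delta+\vartheta(h)\big)+C_\delta h^{-1}.\tag{2.1}$$

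*Proof.* *The quadratic term.* Use (1.11) on the shells $|x-y|\asymp r\ge h$, and (1.12) for $|x-y|\le h$. This gives $\mathsf I_{w_\delta}(R)\le Ch^{-2}\Theta$.

*The local density term.* By (1.9) and (1.3), $\rho^{\mathsf T}=k^3/(6\pi^2h^3)+O(h^{-1})$ and $\rho_R=O(h^{-2})$. Taylor's formula and (1.12) give
$$\mathsf I^{\rm LDA}[\rho]-\mathsf I^{\rm LDA}[\rho^{\mathsf T}]=\frac2{\pi h}\int k\rho_R+O\big(h^{-2}\vartheta(h)^2+h^{-1}\big).$$

*The cross term.* It remains to show that $\iint w_\delta E^{\mathsf T}\overline R$ equals $(\pi h)^{-1}\int k\rho_R$ within the stated error. Let
$$\phi(z)=-\int_{|z|}^\infty\zeta(s/\delta)s^{-2}ds .$$
This function is supported in $|z|\le\delta$ and satisfies
$$z\cdot\nabla\phi=w_\delta,\qquad |\phi|\le|z|^{-1},\qquad|\nabla\phi|\le|z|^{-2},\qquad \Delta\phi=4\pi\,\boldsymbol\delta(z)+\phi_2 .$$
Here $\boldsymbol\delta$ is the Dirac mass, and $\phi_2$ is smooth and supported in $\delta/2\le|z|\le\delta$.

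By the Leibniz rule,
$$\tfrac12\big(H(\phi\Pi)+(\phi\Pi)H\big)=\phi\,H\Pi-ih\nabla\phi\cdot(\mathbf P\Pi+\Pi\mathbf P)-h^2(\Delta\phi)\Pi .$$
Inserting (1.5), we obtain
$$w_\delta E^{\mathsf T}=4\pi h^2\Pi\,\boldsymbol\delta(x-y)+\tfrac12\big(H(\phi\Pi)+(\phi\Pi)H\big)+i\nabla\phi\cdot Z+h^2\phi_2\Pi-\phi\,H\Pi .\tag{2.2}$$
We pair the five terms with $\overline R$.

1. By (1.9) and (1.12), the first term gives $(\pi h)^{-1}\int k\rho_R+O(h^{-2}\vartheta(h))$.

2. Since $R$ commutes with $H$, integration by parts turns the second term into $\iint\phi\Pi\,\overline{HR}$. On a shell of radius $r\ge h$, and on the ball of radius $r=h$, the $L^2$ norm of $\phi\Pi$ is at most $Ch^{-2}r^{-1/2}$. By (1.11), the norm of $HR$ there is at most $Cr^{1/2}\vartheta(r)^2$. The total is $O(h^{-2}\Theta)$.

3. On a shell of radius $r\ge h$, the norm of $\nabla\phi\cdot Z$ is at most $Ch^{-1}r^{1/2}$, and so is the norm of $R$. The sum over the shells is $O(h^{-2}\delta)$. For $|x-y|\le h$ we use $|\nabla\phi\cdot Z|\le C|x-y|^{-2}$ and $|R|\le Ch^{-2}$, which give $O(h^{-1})$.

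4. The fourth term is bounded by $C_\delta$, so it contributes at most $C_\delta\|R\|_2\le C_\delta h^{-1}$.

5. The last term contributes $O(h^\infty)$ by Proposition 1.1(iii). ∎

### 2.2. Away from the diagonal

**Proposition 2.2.** *Let $w$ be continuous and even, vanish near $0$, and tend to $0$ at infinity. Then $\mathsf I_w(E)=O(h^{-2})$. Under (L),*
$$\lim_{h\to0}h^2\mathsf I_w(E)=\frac1{8\pi^4}\int_\Sigma\int_0^\infty\frac{w(x_t-x_0)}{t^2}\,dt\,d\sigma .\tag{2.3}$$

*Proof.* Replace $\chi(t)$ by $\chi(t/\theta)$ in the definition of $E^{\mathsf T}$, with $\theta$ small. The resulting kernel is negligible on $\operatorname{supp}w(x-y)$, because the phase in (1.1) is non-stationary there. So we may replace $E$ by $f(H/h)$, where $f(\lambda)=f_R(\theta\lambda)$. The first assertion follows from (1.3).

Now assume (L). We claim that for every $\hat g\in C_c^\infty(\mathbb R)$ and every classical periodic symbol $b$ with compact support in $\xi$,
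$$h^2\operatorname{Tr}g(H/h)\operatorname{Op}(b)\to(2\pi)^{-3}\hat g(0)\int_\Sigma b\,d\sigma .\tag{2.4}$$
The part $\chi\hat g$ is covered by (1.2). Let $K$ be the operator corresponding to $(1-\chi)\hat g$. The decay of the kernel of $\operatorname{Op}(b)$, Proposition 1.3 and (1.3) give
$$|\operatorname{Tr}K\operatorname{Op}(b)|\le Ch^{-3}\sum_{l\ge0}2^{-10l}(2^lh)^{3/2}\|K\|_{(2^lh)}=o(h^{-2}).$$
This proves (2.4).

Next let $\hat g\in C_c^\infty$ and $w\in C_c^\infty$. Write $w$ as a superposition of exponentials, and apply Egorov's theorem to $U(-t)e^{iq\cdot x}U(t)\chi_0(H)e^{-iq\cdot x}$. We find
$$w\cdot\big(U(t)\chi_0(H)\big)\equiv U(t)\operatorname{Op}(b_t),\qquad b_t=w(x_t-x_0)\chi_0(p)+O(h).$$
Therefore
$$\mathsf I_w(g(H/h))=\frac1{2\pi}\int\hat g(t)\operatorname{Tr}\big(\bar g(H/h)U(t)\operatorname{Op}(b_t)\big)dt+O(h^\infty).$$
Apply (2.4) to $\bar g(\lambda)e^{-it\lambda}$. By dominated convergence,
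$$h^2\mathsf I_w(g(H/h))\to(2\pi)^{-4}\int_\Sigma\int_{\mathbb R}|\hat g(t)|^2w(x_t-x_0)\,dt\,d\sigma .\tag{2.5}$$
By (1.3) and uniform approximation, this extends to the $w$ of the proposition.

Finally take $g(\lambda)=f(\lambda)-f_R(T\lambda)$. Majorizing $f_R^2$ as in (b) and using (2.4), we get
$$\limsup_{h\to0}h^2\|f_R(TH/h)\|_2^2\le C/T .$$
Letting $T\to\infty$, we see that (2.5) holds for $f$. Wherever $w(x_t-x_0)\ne0$ we have $|\hat f(t)|^2=t^{-2}$. By invariance of $\sigma$, positive and negative times contribute equally. This gives (2.3). ∎

## 3. Dirac energy: calculations

### 3.1. Local part

Denote by $\mathcal L_h$ the sum of the first two terms on the right of (0.7).

**Proposition 3.1.** *Up to an error $O(\delta)+o_{h\to0}(1)$,*
$$h^2\big(\mathsf I_{w_\delta}(E^{\mathsf T})-\mathsf I^{\rm LDA}[\rho^{\mathsf T}]\big)=\mathcal L_h-\int_0^1\eta(s)\Big(\frac{\int k^2}{4\pi^3(\delta s)^2}+\frac{\int|\mathbf B|^2}{72\pi^3}\log\frac1{\delta s}\Big)ds .\tag{3.1}$$

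*Proof.* We first show that (1.8) may be used on the whole support of $w_\delta$. For $h\le r\le\delta$ put
$$M(r)=\iint\eta(|x-y|/r)\,|E^{\mathsf T}|^2 .$$
By Proposition 1.1(ii), modulo $O(h^\infty)$ we have $M(r)=h^{-2}r^{-1}F(r,h/r)$, where
$$F(r,\epsilon)=\int_{\mathcal O}\int\eta(|z|)\Big|\sum_\pm e^{i\Psi_\pm/\epsilon}b_\pm\Big|^2dz\,dX .$$
The phase $\Psi_+-\Psi_-$ has no critical points in $z$. So the mixed term is flat at $\epsilon=0$, and $F$ is smooth on $[0,\delta_0]\times[0,1]$.

Hence $F$ differs from its Taylor polynomial of degree two in $r$ by $O(r^3)$, uniformly in $\epsilon$. For fixed $\epsilon$ this polynomial is obtained by inserting (1.8), with $h=r\epsilon$ and $u=z/\epsilon$. The resulting error in $\int_h^\delta M(r)r^{-2}dr$ is $O(h^{-2}\delta)$. The scales $r\le h$ are covered directly by (1.8), with error $O(h^{-1})$. Thus
$$\mathsf I_{w_\delta}(E^{\mathsf T})=h^{-4}\int_{\mathcal O}\int\frac{\zeta(h|u|/\delta)}{|u|}\big(G^2+2h^2GG_2\big)du\,dX+O(h^{-2}\delta+h^{-1}).$$
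By (1.9),
$$\mathsf I^{\rm LDA}[\rho^{\mathsf T}]=h^{-4}\int\frac{k^4}{4\pi^3}+h^{-2}\int\frac{2k}\pi G_2(X,0)+O(h^{-1}).$$

It remains to evaluate the $u$-integrals. Put $\Lambda=k\delta/h$ and $\ell=\gamma+\int\eta(s)\log(2\Lambda s)\,ds$. We have $\int_0^\infty(\sin v-v\cos v)^2v^{-5}dv=1/4$. The non-oscillating part of this integrand is $(1+v^2)/(2v^5)$. Therefore
$$\int\frac\zeta{|u|}G^2du=\frac{k^4}{4\pi^3}\Big(1-\Lambda^{-2}\int\eta(s)s^{-2}ds\Big)+O(\Lambda^{-4}).$$
This cancels the leading local density term and gives the $\delta^{-2}$ term of (3.1).

Next we use the identities
$$\frac{(\sin v-v\cos v)\cos v}{v^2}=-\frac d{dv}\frac{\sin2v}{2v}-\frac{\sin^2v}v,$$
$$\frac{(\sin v-v\cos v)(v\sin v+\cos v)}{v^2}=-\frac d{dv}\frac{\sin2v}{2v}-\frac{\sin2v}2 .$$
Their integrals against $\zeta(v/\Lambda)$ are $1-\ell/2+o(1)$ and $3/4+o(1)$. By (1.7),
$$2\int\frac\zeta{|u|}GG''du-\frac{2k}\pi G''\big|_{u=0}=\frac{1-\ell}{4\pi^3}+o(1),$$
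$$2\int\frac\zeta{|u|}G\,k^2G'''du-\frac{2k^3}\pi G'''\big|_{u=0}=-\frac1{16\pi^3}+o(1).$$

By (1.10), the $G_2$ terms therefore contribute
$$\int\Big[\Big(\frac5{36}\Delta V+\frac{|\mathbf B|^2}{18}\Big)\frac{\ell-1}{4\pi^3}-\frac1{16\pi^3}\Big(\frac{\Delta V}{18}+\frac29|\mathbf B|^2+\frac13|\nabla k|^2\Big)\Big]+o(1).$$
By periodicity,
$$\int\Delta V=0,\qquad\int\Delta V\log k=2\int|\nabla k|^2.\tag{3.2}$$
So the contribution equals
$$\frac1{72\pi^3}\int|\mathbf B|^2(\ell-2)+\frac{10-3}{144\pi^3}\int|\nabla k|^2+o(1),$$
which proves (3.1). ∎

### 3.2. Classical part

**Proposition 3.2.** *The limit $\mathcal N=\lim_{\delta\to0}\mathcal N(\delta)$ exists in $(-\infty,+\infty]$. If $\mathbf A=0$, then $\frac7{144\pi^3}\int|\nabla k|^2+\mathcal N=\mathcal C$, and the inner integral in (0.8) is $O(t^3)$ as $t\to0$.*

*Proof.* Fix a small $t_1>0$. The part of (0.5) with $t\ge t_1$ converges monotonically as $\delta\to0$. For $t\le t_1$, invariance of $\sigma$ lets us replace $|x_t-x_0|$ by $d(t)=|x_{t/2}-x_{-t/2}|$, which is increasing in $t$.

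On $\Sigma$ we have $\dot x=2k\omega$ with $|\omega|=1$, and $d\sigma=\frac k2\,d\omega\,dx$. The equation of motion is $\ddot x=2(\dot x\times\mathbf B-\nabla V)$. It gives
$$d(t)=2kt\big(1-\kappa t^2+O(t^4)\big),\qquad \kappa=\tfrac1{12}V''[\omega,\omega]+\tfrac16|\omega\times\mathbf B|^2+(\text{a term odd in }\omega).$$
Hence, for every function $\varphi(x)$,
$$\int_\Sigma\frac{\kappa\varphi}{2k}\,d\sigma=\frac\pi{36}\int\varphi\,(\Delta V+4|\mathbf B|^2).\tag{3.3}$$

The solution of $d(t_\delta)=\delta$ satisfies $t_\delta^{-2}=4k^2\delta^{-2}-2\kappa+O(\delta^2)$. Therefore
$$\int_{t_\delta}^{t_1}\frac{dt}{t^2d(t)}=\frac k{\delta^2}+\frac\kappa{2k}\Big(\log\frac{2kt_1}\delta-1\Big)-\frac1{4kt_1^2}+\int_0^{t_1}\Big(\frac1{d(t)}-\frac{1+\kappa t^2}{2kt}\Big)\frac{dt}{t^2}+o(1).$$
Integrate over $\Sigma$ and divide by $8\pi^4$. By (3.2) and (3.3), the divergent terms are exactly those subtracted in (0.5). So the limit exists.

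If $\mathbf A=0$, the integral of $\kappa/2k$ over $\Sigma$ vanishes, which gives the bound $O(t^3)$. The term containing $\log k$ contributes $\frac1{144\pi^3}\int|\nabla k|^2$. Finally, $(4kt_1^2)^{-1}=\int_{t_1}^\infty(2kt^3)^{-1}dt$. Collecting the terms gives (0.8). ∎

### 3.3. Main theorem

**Theorem 3.3.** *Let $V$ and $\mathbf A$ be smooth and periodic, and let (0.2) hold.*

*(i) Estimate (0.6) holds.*

*(ii) Under condition (L), $\mathcal N$ is finite and the asymptotics (0.7) holds.*

*(iii) If (L) holds and $\mathbf A=0$, then $h^2(\mathsf I-\mathsf I^{\rm LDA}[\rho])\to\mathcal C$, with $\mathcal C$ given by (0.8).*

*Proof.* We have $\mathsf I=\mathsf I_{w_\delta}(E)+\mathsf I_{w^\delta}(E)$. Statement (i) follows from Propositions 2.1, 2.2 and 3.1 with $\delta=\delta_0$.

Now assume (L), and put $D_h=h^2(\mathsf I-\mathsf I^{\rm LDA}[\rho])-\mathcal L_h$. Note that
$$w^\delta(z)=|z|^{-1}\int\eta(s)\mathbf 1_{\{|z|>\delta s\}}\,ds .$$
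So the same three propositions give
$$\limsup_{h\to0}\Big|D_h-\int\eta(s)\mathcal N(\delta s)\,ds\Big|\le\frac C{|\log\delta|}.$$
For fixed $\delta$ the integral is finite, so $D_h$ is bounded as $h\to0$. The inequality then shows that the integral stays bounded as $\delta\to0$. By Proposition 3.2, $\mathcal N$ is finite and $D_h\to\mathcal N$. This proves (ii). Statement (iii) follows from Proposition 3.2. ∎

## 4. Gradient expansion

In this section $\mathbf A=0$, and $V=V(x_1)$ has period $L$. We take $\mathcal O=[0,L]\times[0,1]^2$. Condition (L) holds, so Theorem 3.3(iii) applies.

By (1.3), (1.12) and Proposition 1.1(i), we have $h\nabla(6\pi^2\rho)^{1/3}\to\nabla k$ in $L^2(\mathcal O)$. Thus the gradient expansion (0.4) is equivalent to
$$\mathcal C=\frac{9\mu}{16\pi^3}\int|\nabla k|^2 .\tag{4.1}$$

Write $x,\xi$ for the first position and momentum coordinates. Let a bar and $\operatorname{Var}$ denote the mean and the variance along the trajectory over $[0,t]$. The transverse momentum is conserved, and its square equals $k^2-\xi^2$. Hence the displacement in $\mathbb R^3$ has length $2tm$, where
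$$m^2=\overline{k^2}-\operatorname{Var}\xi .$$
Integrating out the transverse variables gives $d\sigma=\pi\,dx\,d\xi$ on $\{|\xi|\le k(x)\}$. So (0.8) becomes
$$\mathcal C=\frac1{18\pi^3}\int_0^Lk'^2dx+\frac1{16\pi^3}\int_0^\infty\frac{Y(t)}{t^3}dt,\qquad Y(t)=\int_0^L\int_{-k}^k\Big(\frac1m-\frac1k\Big)d\xi\,dx .\tag{4.2}$$

### 4.1. Weak potentials

**Theorem 4.1.** *Let $V=-1+\alpha W(x_1)$, with $W$ smooth, periodic and non-constant. Then*
$$\lim_{\alpha\to0}\frac{\mathcal C}{\int|\nabla k|^2}=\frac9{16\pi^3}\cdot\frac{10}{81}.$$

*Proof.* Let $\alpha>0$, changing the sign of $W$ if necessary. Along a trajectory, $\xi^2$ varies by $O(\alpha)$ and $\dot\xi=O(\alpha)$. Hence
$$\operatorname{Var}\xi\le C\min(\alpha,\ \alpha^2t^2,\ \alpha^2/\xi^2).$$
By invariance of the measure, we may replace $1/k$ in (4.2) by $\overline{1/k}$. Taylor's formula gives
$$\frac1m-\overline{1/k}=\Big(\frac12+O(\alpha)\Big)\operatorname{Var}\xi-\frac38\alpha^2\operatorname{Var}W+O(\alpha^3).$$

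It follows that $|Y|\le C\alpha^2t$ for $t\ge1$. For $t\le1$, the function $Y$ is smooth in $(t,\alpha)$. It is $O(\alpha^2)$, and it is $O(t^4)$ by Proposition 3.2. Hence $|Y|\le C\alpha^2t^4$ there. We may therefore pass to the limit under the integral $\int\alpha^{-2}Yt^{-3}dt$.

For fixed $t$ and $s\le t$,
$$\xi(s)-\xi=-\alpha\,\frac{W(x+2\xi s)-W(x)}{2\xi}+O(\alpha^2).$$
Write $W=\sum W_qe^{iqx}$ and $\varphi(s)=1-s^{-2}\sin^2s$. Then
$$\lim_{\alpha\to0}\alpha^{-2}Y(t)=L\sum_q|W_q|^2\int_{-1}^1\frac{1-3\xi^2}{8\xi^2}\,\varphi(q\xi t)\,d\xi .$$
Since $\varphi(s)=s^2/3+O(s^4)$, there is an absolute constant $c_*$ such that
$$\int_\epsilon^\infty\frac{\varphi(q\xi t)}{t^3}dt=q^2\xi^2\Big(c_*-\frac13\log|q\xi\epsilon|+O(q^2\epsilon^2)\Big).$$

We have $\int_0^1(1-3\xi^2)d\xi=0$ and $\int_0^1(1-3\xi^2)\log\xi\,d\xi=-2/3$. Letting $\epsilon\to0$, we obtain
$$\int_0^\infty Yt^{-3}dt\sim\frac{\alpha^2}{18}\int_0^LW'^2dx\sim\frac29\int_0^Lk'^2dx .$$
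The coefficient in (4.2) is thus $\frac1{18\pi^3}+\frac1{72\pi^3}=\frac9{16\pi^3}\cdot\frac{10}{81}$. ∎

### 4.2. Distant barriers

**Theorem 4.2.** *Let $W\in C_c^\infty((0,1))$, with $0\le W\le1/4$ and $W\ne0$. Let*
$$V=-1+\sum_{n\in\mathbb Z}W(x_1-nL),\qquad L\ge2 .$$
*Then there are $\mathcal C_\infty\in\mathbb R$ and $c_W>0$ such that*
$$\mathcal C=\mathcal C_\infty-\frac{c_W}L+o(L^{-1})\qquad\text{as }L\to\infty .\tag{4.3}$$
*Consequently, (0.4) fails for every $\mu$. More generally, there are no $n$ and $f$ such that $\mathcal C=\int f(k,\nabla k,\dots,\nabla^nk)\,dx$ for all smooth periodic $V=V(x_1)<0$.*

*Proof.* The first term of (4.2) does not depend on $L$. Write $Y_L$ for $Y$. Let $Y_\infty$ be the same integral for a single barrier, with $x$ running over $\mathbb R$. The speed is at most $2$, so $Y_L(t)=Y_\infty(t)$ for $2t<L-1$.

We have $m\ge1/2$. Indeed, if the conserved quantity $\xi^2+V+1$ is at most $1/2$, then the squared transverse momentum is at least $1/2$. Otherwise $|\xi|\ge1/2$ at all times. Therefore $|Y_L|\le CL$ and $|Y_\infty(t)|\le C(1+t)$.

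Define $\mathcal C_\infty$ by (4.2) with $Y_\infty$. Substituting $t=L\tau$ gives
$$16\pi^3L(\mathcal C-\mathcal C_\infty)=\int_{(L-1)/2L}^\infty\frac{Y_L(L\tau)-Y_\infty(L\tau)}L\,\frac{d\tau}{\tau^3}.\tag{4.4}$$
By the bounds above, dominated convergence applies.

Initial points inside the barriers do not contribute to the limit. Consider an initial point outside them, with $|\xi|=a>0$. Put $a_0^2=\max W$.

If $a>a_0$, the trajectory crosses each barrier in a bounded time, and $m\to1$.

If $a<a_0$ and $a^2$ is not a critical value of $W$, the trajectory is reflected in a bounded time. By Sard's theorem this covers almost every $a<a_0$. After rescaling by $L$, the motion tends to the billiard in a unit interval, with path length $s=2a\tau$. Let $D\in[0,1]$ be the ratio of the displacement to $s$. Then
$$\frac1m-1\to g_a(D)=(1-a^2+a^2D^2)^{-1/2}-1,\qquad 0\le g_a(D)\le g_a(0).$$

Let $y_a(s)$ be the average of $g_a(D)$ over initial points in the unit interval. For a single wall, the corresponding integral is
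$$\int_0^sg_a(|2x/s-1|)\,dx=s\bar g_a,\qquad \bar g_a=\int_0^1g_a(D)\,dD .$$
The two coincide for $s\le1$. So (4.4) tends to
$$8\int_0^{a_0}a^2\int_1^\infty\frac{y_a(s)-s\bar g_a}{s^3}\,ds\,da\ \le\ 8\int_0^{a_0}a^2\Big(\frac{g_a(0)}2-\bar g_a\Big)da .$$

Convexity of $(1-u)^{-1/2}$ gives $\bar g_a\ge a^2/3$. For $a\le1/2$ it also gives
$$\frac{g_a(0)}2\le2\Big(\frac2{\sqrt3}-1\Big)a^2<0.31\,a^2 .$$
The limit is therefore negative, which proves (4.3).

On this family of potentials, any integral $\int f(k,\dots,\nabla^nk)\,dx$ is an affine function of $L$. This is incompatible with (4.3). In particular, (4.1) cannot hold for all $L$. ∎

### 4.3. Problems and remarks

**Remark 4.3.** Some dynamical condition is needed in (0.7). If the periodic trajectories in $\mathbb R^3$ have positive measure, the time integral in (0.5) diverges at their periods, and $\mathcal N=+\infty$.

**Remark 4.4.** The results concern the exchange energy alone. We make no claim about the correlation energy, which contains the effect of screening.

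**Problem 4.5.** Remove condition (0.2) and allow Coulomb singularities. For heavy atoms, computations [ARCB] indicate a correction of order $Z\log Z$ to the local density approximation. Determine its coefficient.

**Problem 4.6.** Decide whether (L) holds for generic periodic potentials in three variables.

**Problem 4.7.** Extend (0.7) to the strong magnetic fields of [I2].
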